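\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage[arrow,curve,matrix]{xy}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\drefl}{d_{\mathrm{refl}}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\wtilde}{\widetilde}
\newcommand{\what}{\widehat}

\title{Pull-back of reflexive differential forms via Stokes' theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
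  Kebekus proved that reflexive differential forms on a klt space can be pulled
  back along every morphism from a normal variety, even one that maps into the
  singular locus.  We give a short proof.  Beyond textbook complex geometry, it
  uses only resolution of singularities and the rationality of klt
  singularities.

  In particular, we do not assume the extension theorem of
  Greb--Kebekus--Kov\'acs--Peternell.  We prove it by one integration by parts.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Introduction and statement of main result}

A \emph{reflexive $p$-form} on a normal complex variety $X$ is a regular
$p$-form on the smooth locus $X_{\reg}$.  These forms make up a sheaf
$\Omega^{[p]}_X$.  Since nothing is required of them near the singularities,
there is no evident way to pull them back along a morphism $f : Z \to X$.  If
$f(Z)$ meets $X_{\reg}$, the usual pull-back might have poles.  If it does not,
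the usual pull-back is defined nowhere.

\subsubsection*{Main result}

Kebekus showed that both problems can be solved when $X$ is a \emph{klt base
space}, that is, when $(X,D)$ is Kawamata log terminal for some effective
$\bQ$-divisor $D$.  Our purpose is to give a simpler proof of his theorem.

\begin{thm}[{Pull-back of reflexive forms, \cite[Thms.~1.3 and 5.2]{Keb13}}]\label{thm:intro}
  Every morphism $f : Z \to X$ from a normal variety to a klt base space induces
  a morphism of sheaves
  \[
    \drefl f : f^* \Omega^{[p]}_X \to \Omega^{[p]}_Z .
  \]
  These morphisms are characterised by the composition law and by agreement with
  the usual pull-back on smooth loci.
\end{thm}

Section~\ref{sec:main} gives the full statement, which is the one we prove.

\subsubsection*{Earlier proofs}

We know of three proofs.  The original one takes two deep results as input.  The
first is the extension theorem \cite[Thm.~1.4]{GKKP11}, which is the case where
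$f$ is a resolution and which was proved using the minimal model program.  The
second is the rational chain connectedness of the fibres of a resolution, due to
Hacon and McKernan \cite{HM07}.  They are combined through a theory of K\"ahler
differentials modulo torsion.  Huber and J\"order \cite[Sect.~5]{HJ14} start from
the same two results and combine them through descent in the h-topology.
Kebekus and Schnell \cite{KS21} generalise both the extension theorem and
Theorem~\ref{thm:intro} to rational singularities, using the Decomposition
Theorem for Saito's Hodge modules.

The proof below uses none of these results or theories, and no mixed Hodge
structures.  The only theorem about klt spaces that it quotes is that their
singularities are rational.  A reader who grants the extension theorem, as
\cite{Keb13} and \cite{HJ14} do, may skip Section~\ref{sec:ext}.

\subsection{Scope of the argument}

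The klt hypothesis enters twice: reflexive forms of top degree have no poles on a
resolution, and Fact~\ref{fact:elkik} holds.  Both properties are shared by all
varieties with rational singularities, \cite[Sect.~5.1]{KM98}.  The argument
therefore also gives the algebraic case of \cite[Thm.~1.10]{KS21}.  Both
properties fail for the cone over an elliptic curve, and so does the theorem,
\cite[Sect.~1.2]{Keb13}.

\subsection{Idea of proof and outline of paper}

Let $\sigma$ be a reflexive $p$-form on a klt base space $X$, and let
$\pi : Y \to X$ be a resolution.  After passing to a cover of $Z$, any morphism
$f : Z \to X$ lifts to $Y$.  One would like to pull back $\pi^*\sigma$ along the
lift.  Part~\ref{part:1} proves the two statements that make this possible.

\begin{description}
\item[The form $\pi^*\sigma$ has no poles] We use descending induction on $p$.
  The forms $d\sigma$ and $dz \wedge \sigma$, for $z$ a function on $X$, have
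  degree $p+1$ and are thus regular on $Y$.  Stokes' theorem bounds the local
  $L^2$-norm of $\pi^*\sigma$ in terms of these forms.  See
  Section~\ref{sec:ext}.

\item[The choice of lift does not matter] This reduces to the vanishing of
  holomorphic forms of positive degree on a fibre of $\pi$.  Such a form extends
  to a closed $C^\infty$ form near the fibre.  By rationality its conjugate is
  $\dbar$-exact on the fibre, so its norm is zero by Stokes' theorem.  See
  Section~\ref{sec:indep}.
\end{description}

Part~\ref{part:2} descends the resulting form to $Z$ and checks functoriality.

\subsection{Sources of the ideas}

The criterion of Proposition~\ref{prop:crit} is a variant of
\cite[Thm.~1.1]{KS21}, where it is also used to pass from higher to lower degree.
The use of $d\sigma$ in extension problems goes back to \cite{SS85}.  What is new
here, as far as we know, is the proof; Kebekus and Schnell ask for an analytic
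one.  Our estimate is a Hardy-type inequality in the tradition of
Donnelly--Fefferman \cite{DF83}, with a cut-off familiar from the extension
theory of positive currents \cite{Sib85}.

Lemma~\ref{lem:fibre} is in substance due to Namikawa, \cite[Lem.~1.2]{Nam01},
who uses mixed Hodge structures.  We use instead the Poincar\'e lemma on normal
crossing spaces, as in \cite{GS75}.  The idea of replacing rational chain
connectedness by Namikawa's lemma is suggested in \cite[Sect.~6.1]{Keb13}; see
also \cite[Sect.~14]{KS21}.  Claim~\ref{claim:contr} is a pointwise version of
the filtration argument of \cite{Keb13}, and the conclusion of
Theorem~\ref{thm:indep} is the descent condition of \cite{HJ14}.  The formal
arguments of Part~\ref{part:2} follow \cite[Sects.~6--7]{Keb13}, with Galois
descent as in \cite{HJ14}.  All these steps are proved in full below.

\subsection{Notation and global conventions}

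Varieties are irreducible and defined over $\bC$.  A \emph{resolution} is a
proper birational morphism from a smooth variety.  A pair $(X,D)$, with $X$
normal and $D \geq 0$, is klt if $K_X+D$ is $\bQ$-Cartier and all coefficients of
$K_Y - \pi^*(K_X+D)$ exceed $-1$, for every resolution $\pi : Y \to X$.  Here
$K_X$ and $K_Y$ are the divisors of one and the same rational form of top degree.

We regard reflexive forms as rational forms with no pole along any prime divisor.
The symbol $g^*$ always means the usual pull-back.  It applies to regular forms
if $g$ is a morphism of smooth varieties.  It applies to rational forms if $g$ is
dominant, and is then injective.  The restriction $\tau|_M$ of a form to a
submanifold $M$ is its pull-back under the inclusion.

\begin{fact}[{Resolution of singularities, \cite{Hir64}, with Chow's lemma}]\label{fact:hironaka}
  Every variety $X$ has a resolution that is an isomorphism over $X_{\reg}$.  If
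  $X$ is affine and $T \subsetneq X$ is closed, then any two resolutions of $X$
  are dominated by a projective resolution in which the reduced preimage of $T$
  is a divisor with simple normal crossings.
\end{fact}

\begin{fact}[{Klt singularities are rational, \cite{Elk81}, \cite[Thm.~5.22]{KM98}}]\label{fact:elkik}
  If $\pi : Y \to X$ is a resolution of a klt base space, then
  $R^q\pi_*\sO_Y = 0$ for all $q>0$.  By the comparison theorem for proper
  morphisms, \cite[XII, Thm.~4.2]{SGA1}, the same holds in the analytic topology.
\end{fact}

We will repeatedly use the following consequence of Fact~\ref{fact:hironaka}.

\begin{lem}[Lifting of morphisms]\label{lem:lift}
  Let $f : Z \to X$ and $\pi : Y \to X$ be morphisms of varieties, with $\pi$
  proper and surjective.  Then there are a smooth variety $V$, a proper
  surjection $g : V \to Z$ and a morphism $a : V \to Y$ with
  $\pi \circ a = f \circ g$.
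\end{lem}
\begin{proof}
  Resolve an irreducible component of $Z \times_X Y$ that dominates $Z$.
\end{proof}

\part{Differential forms on a resolution}\label{part:1}

\section{Extension of reflexive forms}\label{sec:ext}

\begin{thm}[{Extension theorem, \cite[Thm.~1.4]{GKKP11}}]\label{thm:ext}
  If $\sigma$ is a reflexive $p$-form on a klt base space $X$ and
  $\pi : Y \to X$ is a resolution, then $\pi^*\sigma$ is regular on $Y$.
\end{thm}

We deduce this from a criterion that makes no assumption on the singularities.

\begin{prop}[Regularity criterion]\label{prop:crit}
  Let $X \subseteq \bC^N$ be a closed subvariety of dimension $n$, with
  coordinate functions $z_1, \dots, z_N$.  Assume that the blow-up $Y \to X$ of a
  non-zero ideal $(g_0, \dots, g_m) \subseteq \sO_X(X)$ is smooth, and let
  $E \subset Y$ be the common zero set of the $g_j$.  Let $\sigma$ be a regular
  $p$-form on $Y \setminus E$, where $p<n$.  If $d\sigma$ and all the forms
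  $dz_\nu \wedge \sigma$ are regular on $Y$, then so is $\sigma$.
\end{prop}

\subsection{Proof of Proposition~\ref*{prop:crit}}

\subsubsection{Setup}

On $Y \setminus E$, set
\[
  \varphi := \sum |z_\nu|^2 + \log \sum |g_j|^2 .
\]
The blow-up $Y$ is a closed submanifold of $\bC^N \times \bP^m$.  The sum of the
Euclidean and Fubini--Study forms restricts to a K\"ahler form $\omega$ on $Y$,
and $\omega = i\partial\dbar\varphi$ on $Y \setminus E$.  We measure
$(q,0)$-forms by the positive definite Hermitian metric given by
\[
  \langle \alpha, \beta \rangle \, \omega^n
  = i^{q^2} \alpha \wedge \bar\beta \wedge \omega^{n-q} .
\]

Let $\rho$ be the pull-back to $Y$ of a real $C^\infty$ function with compact
support in $\bC^N$.  Its support $K \subseteq Y$ is compact.  Consider the
$(p+1,0)$-forms
\[
  \alpha := \rho \, \partial\varphi \wedge \sigma
  \quad\text{and}\quad
  \beta := \rho \, d\sigma + 2\, \partial\rho \wedge \sigma,
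  \quad\text{so that}\quad
  \partial(\rho^2\sigma) = \rho\beta .
\]
Since $\partial\rho$ is a combination of the $dz_\nu$ with $C^\infty$
coefficients, the hypothesis implies that $\beta$ is $C^\infty$ on all of $Y$.  In
particular, $|\beta|$ is bounded.

Locally on $Y$, the ideal $(g_0, \dots, g_m)$ has a single generator $h$, and
$\varphi - \log|h|^2$ is $C^\infty$.  By Weierstrass preparation,
$|h|^{-2\delta}$ is locally integrable for small $\delta>0$.  As $K$ is compact,
we can fix $\delta>0$ such that the function $u := e^{\delta\varphi}$, which is
bounded on $K$, has $1/u$ integrable on $K$.

\subsubsection{Integration by parts}

Choose a non-decreasing $C^\infty$ function $\kappa : \bR \to [0,1]$ that is $0$ on
$(-\infty,0]$ and $1$ on $[1,\infty)$.  Given an integer $k$, put
$\kappa_k := \kappa(\varphi+k)$ and $\chi(s) := \kappa(s+k)(1+e^{\delta s})$.
Since $\kappa' \geq 0$,
\begin{equation}\label{eq:chi}
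  \chi(\varphi) = \kappa_k (1+u)
  \quad\text{and}\quad
  \chi'(\varphi) \geq \kappa_k \, \delta u .
\end{equation}
The $(n-1,n)$-form
\[
  \gamma := \chi(\varphi) \, i\dbar\varphi \wedge
  i^{p^2} \rho^2 \sigma \wedge \bar\sigma \wedge \omega^{n-p-1}
\]
has compact support in $Y \setminus E$, because $\varphi$ tends to $-\infty$
along $E$.  We have $\partial\bar\sigma = 0$, $\partial\omega = 0$ and
$(-1)^p \, i^{p^2+1} = i^{(p+1)^2}$.  Differentiating the factors
$i\dbar\varphi$, $\chi(\varphi)$ and $\rho^2\sigma$ in turn therefore gives
\[
  d\gamma = \partial\gamma =
  \Bigl( \chi(\varphi) \rho^2 |\sigma|^2 + \chi'(\varphi) |\alpha|^2
  + \chi(\varphi) \langle \beta, \alpha \rangle \Bigr) \, \omega^n .
\]
By Stokes' theorem, $d\gamma$ has integral zero.  With \eqref{eq:chi} and the
inequality $Bx - Ax^2 \leq B^2/(4A)$ for $A>0$, this yields
\begin{align*}
  \int_{Y \setminus E} \kappa_k \, \rho^2 |\sigma|^2 \, \omega^n
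  & \leq \int_{Y \setminus E} \kappa_k
    \Bigl( (1+u) |\beta| |\alpha| - \delta u |\alpha|^2 \Bigr) \, \omega^n \\
  & \leq \int_{K \setminus E} \frac{(1+u)^2}{4\delta u} \, |\beta|^2 \, \omega^n .
\end{align*}

\subsubsection{End of proof}

The last integral is finite and does not depend on $k$.  Letting $k \to \infty$,
monotone convergence shows that $\rho\sigma$ is square-integrable.  As $\rho$ was
arbitrary, $\sigma$ is square-integrable near every point of $Y$.  It therefore
has no pole along any component of $E$.  \qed

\subsection{Proof of Theorem~\ref*{thm:ext}}

We may assume that $X$ is affine, of dimension $n$.  By properness, the birational
map between two resolutions is defined outside a set of codimension two, so both
carry the same regular forms.  We may thus assume that $\pi$ is projective.  It is
then the blow-up of an ideal, \cite[II, Thm.~7.17]{Har77}, and we use the notation
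of Proposition~\ref{prop:crit}.  Since $\pi$ maps $Y \setminus E$ isomorphically
onto an open subset of $X_{\reg}$, the form $\pi^*\sigma$ is regular on
$Y \setminus E$.

We argue by descending induction on $p$.  If $p = n$ and $\sigma \neq 0$, let
$K_X$ and $K_Y$ be the divisors of $\sigma$ and $\pi^*\sigma$.  Then $K_X + D$ is
effective, and so is its pull-back.  The klt condition shows that the coefficients
of $K_Y$ exceed $-1$.  They are integers, so $K_Y \geq 0$.

If $p<n$, then $d\sigma$ and the $dz_\nu \wedge \sigma$ are reflexive
$(p+1)$-forms on $X$.  They are regular on $Y$ by induction, and
Proposition~\ref{prop:crit} applies.  \qed

\section{Independence of the lift}\label{sec:indep}

By Theorem~\ref{thm:ext}, the form $\pi^*\sigma$ can be pulled back along any
morphism from a smooth variety to $Y$.  The result depends only on the induced
morphism to $X$.

\begin{thm}[Independence of the lift]\label{thm:indep}
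  Let $\sigma$ be a reflexive $p$-form on a klt base space $X$, and let $V$ be a
  smooth variety.  For $l = 1, 2$, let $\pi_l : Y_l \to X$ be a resolution and
  $a_l : V \to Y_l$ a morphism.  If $\pi_1 \circ a_1 = \pi_2 \circ a_2$, then
  $a_1^*(\pi_1^*\sigma) = a_2^*(\pi_2^*\sigma)$.
\end{thm}

\subsection{Holomorphic forms on a fibre}

In the next lemma, neighbourhoods and sheaves refer to the analytic topology.

\begin{lem}[Vanishing of forms on a fibre]\label{lem:fibre}
  Let $\pi : Y \to X$ be a projective resolution of a klt base space, and let
  $t \in X$.  Assume that the set $F := \pi^{-1}(t)$ is a finite union of compact
  complex submanifolds $F_j$, and that each point of $F$ is the centre of a
  coordinate ball in which every $F_j$ is empty or a linear subspace.  Let $\tau$
  be a $C^\infty$ form of degree $q>0$ near $F$.  If every $\tau|_{F_j}$ is a
  holomorphic $q$-form, then every $\tau|_{F_j}$ is zero.
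\end{lem}
\begin{proof}
  We first make $\tau$ closed.  Let $\sK^\bullet$ be the complex of sheaves on $F$
  formed by those germs of $C^\infty$ forms on $Y$ that restrict to zero on every
  $F_j$.  The radial homotopy operator of the Poincar\'e lemma commutes with
  restriction to linear subspaces, and $\sK^0$ contains no non-zero constants.
  Hence $\sK^\bullet$ is exact.  Being a bounded complex of fine sheaves, it stays
  exact on taking global sections.

  Holomorphic forms on the projective manifolds $F_j$ are closed, so $d\tau$ is a
  closed section of $\sK^{q+1}$.  Thus $d\tau = d\eta$ near $F$, for a section
  $\eta$ of $\sK^q$.  Replacing $\tau$ by $\tau - \eta$ does not change the forms
  $\tau|_{F_j}$, so we may assume that $d\tau = 0$.

  The $(0,q)$-component of $\bar\tau$ is now $\dbar$-closed near $F$.  The
  preimages of neighbourhoods of $t$ form a neighbourhood basis of $F$, and
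  $(R^q\pi_*\sO_Y)_t = 0$ by Fact~\ref{fact:elkik}.  By Dolbeault's theorem, this
  component equals $\dbar\theta$ for a $(0,q-1)$-form $\theta$ on a smaller
  neighbourhood of $F$.

  Let $M$ be a connected component of some $F_j$, with K\"ahler form $\omega$.  We
  may assume that $m := \dim M \geq q$.  On $M$, the form $\tau$ is holomorphic
  and $\bar\tau = \dbar\theta$.  Therefore
  \[
    \int_M \tau \wedge \bar\tau \wedge \omega^{m-q}
    = (-1)^q \int_M d\bigl( \tau \wedge \theta \wedge \omega^{m-q} \bigr) = 0 .
  \]
  The left side is a non-zero multiple of the squared $L^2$-norm of $\tau|_M$.
\end{proof}

\subsection{Proof of Theorem~\ref*{thm:indep}}

\subsubsection{Simplifications}

Write $c := \pi_1 \circ a_1 = \pi_2 \circ a_2$.  We are free to replace $V$ by any
smooth variety that dominates it.  In particular, we may assume that $X$ is
affine.  Let $T \subseteq X$ be the closure of $c(V)$.  If $T = X$, both forms
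equal $c^*\sigma$.  Otherwise, choose a projective resolution $\pi : Y \to X$ that
dominates $Y_1$ and $Y_2$ and in which $\pi^{-1}(T)$ is a simple normal crossing
divisor, with components $E_j$.  After two applications of Lemma~\ref{lem:lift},
both $a_1$ and $a_2$ lift to $Y$.  We may therefore assume that $Y_1 = Y_2 = Y$.
Set $\wtilde\sigma := \pi^*\sigma$.

By generic smoothness, there is a dense Zariski-open set
$T^\circ \subseteq T_{\reg}$ over which the $E_j$ and all their intersections are
smooth.  Since $c^{-1}(T^\circ)$ is dense in $V$, it suffices to fix
$t \in T^\circ$ and to show that $a_1^*\wtilde\sigma$ and $a_2^*\wtilde\sigma$ take
the same value in $\bigwedge^p T_v^*V$, for each $v \in c^{-1}(t)$.

\subsubsection{Coordinates along the fibre}

Set $F := \pi^{-1}(t)$ and $F_j := F \cap E_j$.  The fibre $F$ is connected by
Zariski's main theorem.  Choose functions $x_1, \dots, x_r$ on $X$ that restrict
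to local coordinates on $T$ centred at $t$, and view them as functions on $Y$.

Let $y \in F$.  By the choice of $T^\circ$, the differentials $dx_i$ are
independent at $y$ on the intersection of those $E_j$ that contain $y$.  The $x_i$
and local equations of these $E_j$ are thus part of a holomorphic coordinate
system centred at $y$.  In a small ball of this chart,
$F_j = E_j \cap \{x_1 = \dots = x_r = 0\}$.  Lemma~\ref{lem:fibre} therefore
applies to $F$.

In each such chart, the fields $\partial/\partial x_i$ are tangent to all $E_j$.
A partition of unity glues them to $C^\infty$ vector fields
$\xi_1, \dots, \xi_r$ of type $(1,0)$ near $F$, which are tangent to all $E_j$ and
satisfy $dx_k(\xi_i) = \delta_{ik}$.  For $y \in F_j$, the holomorphic tangent
space of $E_j$ splits as
\begin{equation}\label{eq:split}
  T_y E_j = T_y F_j \oplus \bC\,\xi_1(y) \oplus \dots \oplus \bC\,\xi_r(y) .
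\end{equation}

\subsubsection{Contraction with the vector fields}

For a subset $I = \{i_1 < \dots < i_s\}$ of $\{1, \dots, r\}$ with
$0 \leq s \leq p$, consider the $C^\infty$ form of type $(p-s,0)$ near $F$,
\[
  \sigma_I := \wtilde\sigma(\xi_{i_1}, \dots, \xi_{i_s}, -, \dots, -) .
\]

\begin{claim}[Vanishing of contractions]\label{claim:contr}
  All restrictions $\sigma_I|_{F_j}$ are holomorphic.  They vanish if $|I|<p$.
\end{claim}
\begin{proof}
  We use induction on $|I|$.  In one of the charts above, let $\sigma'_I$ be the
  holomorphic form defined like $\sigma_I$, with $\partial/\partial x_i$ in place
  of $\xi_i$.  Along $F_j$, the differences $\partial/\partial x_i - \xi_i$ are
  tangent to $F_j$.  By multilinearity, $(\sigma'_I - \sigma_I)|_{F_j}$ is thus a
  signed sum of contractions of the forms $\sigma_J|_{F_j}$, for
  $J \subsetneq I$, with vector fields on $F_j$.  These forms vanish by induction,
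  and there are none if $I = \emptyset$.  So $\sigma_I|_{F_j}$ is holomorphic.  If
  $|I|<p$, it vanishes by Lemma~\ref{lem:fibre}.
\end{proof}

\subsubsection{End of proof}

If $|I| = p$, then $\sigma_I$ is a function that is holomorphic on each compact
manifold $F_j$.  Since $F$ is connected, it takes a single value $\lambda_I$ on
$F$.  Evaluating on a basis adapted to \eqref{eq:split} and using
Claim~\ref{claim:contr}, we find that
\[
  \wtilde\sigma = \sum_{|I|=p} \lambda_I \, dx_{i_1} \wedge \dots \wedge dx_{i_p}
  \quad \text{on $T_yE_j$, for all $j$ and all $y \in F_j$.}
\]
Since $V$ is irreducible, each $a_l$ factors through one of the $E_j$.  At a point
$v \in c^{-1}(t)$, the form $a_l^*\wtilde\sigma$ therefore equals
$\sum \lambda_I \, d(x_{i_1} \circ c) \wedge \dots \wedge d(x_{i_p} \circ c)$,
which does not depend on $l$.  \qed

\part{The pull-back functor}\label{part:2}

\section{Formulation of the main result}\label{sec:main}

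The precise form of Theorem~\ref{thm:intro} consists of the following two
statements, which correspond to \cite[Thm.~5.2]{Keb13} and
\cite[Sects.~5.2--5.3]{Keb13}.

\begin{thm}[The pull-back functor]\label{thm:main}
  Fix $p \geq 0$.  There is exactly one way to assign a linear map
  \[
    \drefl f : H^0\bigl(X, \Omega^{[p]}_X\bigr) \to H^0\bigl(Z, \Omega^{[p]}_Z\bigr)
  \]
  to every morphism $f : Z \to X$ of klt base spaces so that the following hold.
  \begin{enumerate}
  \item\label{it:functor} The assignment is a contravariant functor.
  \item\label{it:kahler} If $Z^\circ := Z_{\reg} \cap f^{-1}(X_{\reg})$ is not
    empty, then
    $\drefl f(\sigma)|_{Z^\circ} = (f|_{Z^\circ})^*(\sigma|_{X_{\reg}})$ for all
    $\sigma$.
  \end{enumerate}
\end{thm}

\begin{prop}[Normal domains and pull-back on sheaf level]\label{prop:sheaf}
  The map $\drefl f$ is defined whenever $Z$ is normal and $X$ is a klt base
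  space, and it still satisfies the composition law and (\ref{it:kahler}).  It
  commutes with wedge products and exterior derivatives, and is induced by a
  morphism of sheaves $f^*\Omega^{[p]}_X \to \Omega^{[p]}_Z$.
\end{prop}

\section{Preparation for the proof of Theorem~\ref*{thm:main}}

\begin{defn}[Lifting of a morphism]
  A \emph{lifting} $(g,a,\pi)$ of a morphism $f : Z \to X$ is a commutative diagram
  \[
    \xymatrix{
      V \ar[r]^{a} \ar[d]_{g} & Y \ar[d]^{\pi} \\
      Z \ar[r]_{f} & X
    }
  \]
  in which $V$ is a smooth variety, $g$ is dominant and $\pi$ is a resolution.
\end{defn}

\begin{prop}[Construction of the pull-back]\label{prop:const}
  Let $f : Z \to X$ be a morphism from a normal variety to a klt base space, and
  let $\sigma$ be a reflexive $p$-form on $X$.  There is a unique reflexive
  $p$-form $\tau$ on $Z$ such that
  \begin{equation}\label{eq:def}
    g^*\tau = a^*(\pi^*\sigma) \quad \text{for every lifting $(g,a,\pi)$ of $f$.}
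  \end{equation}
\end{prop}
\begin{proof}
  Liftings exist by Lemma~\ref{lem:lift}.  Since $g^*$ is injective, any one of
  them determines $\tau$.  It remains to show existence.

  \smallskip
  \emph{Step 1: a rational form.}  Fix a resolution $\pi_0 : Y_0 \to X$.  The
  generic fibre of $Z \times_X Y_0 \to Z$ has a point over some finite Galois
  extension $L$ of $\bC(Z)$, with group $G$.  Let $Z'$ be the normalisation of $Z$
  in $L$.  The point gives a rational map $Z' \dashrightarrow Y_0$ over $X$.  As
  $Z'$ is normal and $\pi_0$ is proper, this map is defined on a smooth open set
  $V_0 \subseteq Z'$ whose complement has codimension at least two.  Intersecting
  $V_0$ with its translates, we make it $G$-stable.  We obtain a lifting
  $(g_0,a_0,\pi_0)$ of $f$ with source $V_0$.

  For $s \in G$, we have $\pi_0 \circ a_0 \circ s = \pi_0 \circ a_0$.  By
  Theorem~\ref{thm:indep}, the regular form $a_0^*(\pi_0^*\sigma)$ is
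  $G$-invariant.  Since
  $\Omega^p_{L/\bC} = L \otimes_{\bC(Z)} \Omega^p_{\bC(Z)/\bC}$, it equals
  $g_0^*\tau$ for a rational form $\tau$ on $Z$.

  \smallskip
  \emph{Step 2: absence of poles.}  Suppose that $\tau$ has a pole of order
  $m \geq 1$ along a prime divisor of $Z$.  At a general point of a divisor of
  $V_0$ above it, $g_0$ takes the form
  $(w_1, w_2, \dots) \mapsto (w_1^e, w_2, \dots)$ in suitable holomorphic
  coordinates.  Then $g_0^*\tau$ has a pole of order at least $em - (e-1) \geq 1$.
  This contradicts the regularity of $g_0^*\tau$, so $\tau$ is reflexive.

  \smallskip
  \emph{Step 3: arbitrary liftings.}  Let $(g,a,\pi)$ be any lifting, with source
  $V$.  As $V$ and $V_0$ dominate $Z$, some irreducible component of
  $V \times_Z V_0$ dominates both.  Let $b$ and $b_0$ be the projections from its
  smooth locus to $V$ and $V_0$.  By Theorem~\ref{thm:indep},
  \[
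    b^* a^*(\pi^*\sigma) = b_0^* a_0^*(\pi_0^*\sigma) = b_0^* g_0^* \tau = b^* g^* \tau .
  \]
  Since $b^*$ is injective, \eqref{eq:def} follows.
\end{proof}

\section{Proof of Theorem~\ref*{thm:main} and Proposition~\ref*{prop:sheaf}}

In the setting of Proposition~\ref{prop:const}, define $\drefl f(\sigma) := \tau$.
By \eqref{eq:def}, this is linear in $\sigma$.

\subsection{Uniqueness of the functor}

Let $d'$ be any assignment satisfying (\ref{it:functor}) and (\ref{it:kahler}),
and let $(g,a,\pi)$ be a lifting of a morphism $f$ of klt base spaces.  Smooth
varieties are klt base spaces, and (\ref{it:kahler}) forces $d'g = g^*$,
$d'a = a^*$ and $d'\pi = \pi^*$.  Functoriality gives
$g^*\bigl(d'f(\sigma)\bigr) = a^*(\pi^*\sigma)$.  Hence $d'f = \drefl f$.  The same
argument applies when the domain of $f$ is only normal.

\subsection{Existence of the functor}

To check (\ref{it:kahler}), choose a resolution $\pi$ that is an isomorphism over
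$X_{\reg}$.  Then apply \eqref{eq:def} with $g$ the inclusion of $Z^\circ$ and
$a = \pi^{-1} \circ f|_{Z^\circ}$.  In particular, $\drefl$ preserves identities.

For the composition law, let $h : W \to Z$ and $f : Z \to X$ be morphisms, where
$W$ is normal and $Z$, $X$ are klt base spaces.  Choose resolutions
$\mu : \wtilde Z \to Z$ and $\pi : Y \to X$.  Apply Lemma~\ref{lem:lift} to
$f \circ \mu$ and $\pi$ to obtain $q$ and $a$, and then to $h$ and $\mu \circ q$ to
obtain $g$ and $b$.  This gives a commutative diagram
\[
  \xymatrix{
    V \ar[r]^{b} \ar[dd]_{g} & \what Z \ar[r]^{a} \ar[d]^{q} & Y \ar[dd]^{\pi} \\
    & \wtilde Z \ar[d]^{\mu} & \\
    W \ar[r]_{h} & Z \ar[r]_{f} & X
  }
\]
with $V$, $\what Z$ smooth and $g$, $q$ surjective.  It contains liftings of $h$,
of $f$ and of $f \circ h$.  Set $\tau := \drefl f(\sigma)$.  Using \eqref{eq:def}
for these three liftings in turn,
\[
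  g^*\bigl(\drefl h(\tau)\bigr) = b^* q^* (\mu^*\tau) = b^* a^* (\pi^*\sigma)
  = g^*\bigl(\drefl (f \circ h)(\sigma)\bigr) .
\]
As $g^*$ is injective, $\drefl h \circ \drefl f = \drefl(f \circ h)$.
Theorem~\ref{thm:main} follows.  \qed

\subsection{Proof of Proposition~\ref*{prop:sheaf}}

The construction and the two checks above allowed normal domains.  The maps $g^*$,
$a^*$ and $\pi^*$ commute with wedge products, exterior derivatives and
multiplication by functions from $X$.  By \eqref{eq:def}, so does $\drefl f$.

Finally, if $U \subseteq X$ is open and meets $f(Z)$, then $U$ is a klt base space
and every lifting of $f$ restricts to a lifting of $f^{-1}(U) \to U$.  The
pull-back maps for the various $U$ are therefore compatible with restriction.  They
define an $\sO_X$-linear morphism $\Omega^{[p]}_X \to f_*\Omega^{[p]}_Z$, whose
adjoint is the required morphism $f^*\Omega^{[p]}_X \to \Omega^{[p]}_Z$.  \qed

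\end{document}
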